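\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\C{\mathbb{C}}
\def\E{\mathcal{E}}\def\A{\mathcal{A}}\def\B{\mathcal{B}}
\def\D{\mathcal{D}}\def\W{\mathcal{W}}\def\M{\mathcal{M}}
\def\T{\mathbb{T}}\def\g{\mathbf{g}}
\def\tri{\mathsf{t}}\def\tree{\mathsf{h}}
\def\GL{\operatorname{GL}}\def\SL{\operatorname{SL}}
\def\St{\operatorname{St}}\def\Hom{\operatorname{Hom}}
\def\reg{\operatorname{reg}}\def\Im{\operatorname{Im}}

\begin{document}
\title{A hypergeometric formula for $L(E,4)$ and regulators on modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $L(E,4)/\pi^4$ is a rational multiple of a ${}_5F_4$ series when $E$ has conductor $15$. This follows from a general theorem predicted by Beilinson's conjectures. In weight $n=3$ or $4$, every polylogarithmic cocycle built from division values of the Weierstrass function has regulator in $\Q\,L(E,n)/(2\pi i)^{n-1}$ on each elliptic factor $E$ of $X_1(N)$.
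\end{abstract}

\section{Introduction}

Our starting point is the lattice sum
\[
F_s(3,5):=\sum_{n_i=-\infty}^{\infty}\frac{24^s(-1)^{n_1+n_2+n_3+n_4}}{\left((6n_1+1)^2+3(6n_2+1)^2+5(6n_3+1)^2+15(6n_4+1)^2\right)^s}.
\]
It equals $L(E,s)$ for the elliptic curves of conductor $15$, which do not have complex multiplication. Rogers \cite{Ro} translated the Mahler measure conjectures of Deninger \cite{De} and Boyd \cite{Bo} into identities between such sums and hypergeometric functions. His leading example was
\begin{equation}\label{den}
F_2(3,5)=\frac{\pi^2}{15}\sum_{n=0}^{\infty}\binom{2n}{n}^2\frac{256^{-n}}{2n+1},
\end{equation}
which he later proved with Zudilin \cite{RZ}. At $s=3$, Brunault \cite{Br2} showed that the same $L$-function gives the Mahler measure of $(1+x)(1+y)+z$. We will treat $s=4$.

\begin{theorem}\label{thm1}
There is a positive rational number $r$ such that
\begin{equation}\label{main}
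F_4(3,5)=r\pi^4\sum_{n=0}^{\infty}\binom{2n}{n}^2\frac{256^{-n}}{(2n+1)^3}
=r\pi^4\,{}_5F_4\left(\substack{\frac12,\frac12,\frac12,\frac12,\frac12\\ 1,\frac32,\frac32,\frac32};\frac1{16}\right).
\end{equation}
\end{theorem}

Numerically $F_4(3,5)\approx0.924121$, which indicates that $r=32/3375$. We prove that $r$ is rational, but we do not prove this value. Zudilin's note \cite{Zu} collects conjectures of this kind, including one of Cohen for conductor $15$, and we claim no priority for the numerical identity.

Formulas like \eqref{den} and \eqref{main} are expected because the relevant part of $K_{2n-2}(E)$ should have rank one. Beilinson \cite{Be} constructed one element whose regulator is the $L$-value, the hypergeometric series comes from another, and no rank bound is available to compare them. Known proofs therefore compare particular elements. For $n=3$, Brunault and Zudilin \cite{BZ} evaluated a special family of cocycles from \cite{Br1}, and a computer calculation in \cite{Br2} matched Lal\'in's cocycle \cite{La} with a member of that family. The case $n\ge4$ is raised as an open problem in \cite{BZ}.

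Our main theorem makes the comparison for a whole class of cocycles at once, at every level. The terms are defined in Section \ref{s2}.

\begin{theorem}\label{thm2}
Let $E/\Q$ be an elliptic curve of conductor dividing $N$, and let $n\in\{3,4\}$. For every polylogarithmic cocycle $\xi$ of weight $n$ and level $N$, and every $E$-cycle $\gamma$ on $Y_1(N)$,
\[
\int_\gamma\reg\xi\ \in\ \Q\cdot\frac{L(E,n)}{(2\pi i)^{n-1}}.
\]
\end{theorem}

The proof runs as follows. In Sections \ref{s3}--\ref{s5} we factor the regulator through a finite-dimensional space assembled from the homology of $\GL_n(\Z)$ and its parabolic subgroups. Hecke operators act on this space. In Section \ref{s6} we use Franke's theorem \cite{Fr} to show that the eigenvalues of $E$ occur in only one of its pieces. On that piece the regulator is a four-dimensional lattice sum, which we evaluate in Section \ref{s7}. Theorem \ref{thm1} is deduced in Section \ref{s8}.

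Several ingredients are adapted from earlier work. Our complex extends the resolution of the Steinberg module due to Lee and Szczarba \cite{LS}. The link between polylogarithms at torsion points and $\GL_n(\Z)$, and the use of trees and Green currents, are due to Goncharov \cite{Go2,Go3}. Hecke equivariant cocycles on powers of elliptic curves and tori appear in \cite{BCG,SV,Xu}. The cycles of Section \ref{s7} are modelled on the products of Eisenstein symbols in \cite{Be,DS}.

\section{Polylogarithmic cocycles and their regulators}\label{s2}

Let $Y=\Gamma_1(N)\backslash\mathbb H$, and let $\E\to Y$ be the universal elliptic curve. We identify $a\in\Z/N$ with the section $z=a/N$. Put $y=\Im\tau$, and $\chi_\omega(z)=\exp(\pi(z\bar\omega-\bar z\omega)/y)$ for $\omega\in\Z\tau+\Z$. The Green function of $\E$ is
\begin{equation}\label{green}
G(z,\tau)=\log\left|\frac{\theta_1(z,\tau)}{\eta(\tau)}\right|^2-\frac{2\pi(\Im z)^2}{y}=-\frac y\pi\sum_{\omega\neq0}\frac{\chi_\omega(z)}{|\omega|^2}.
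\end{equation}
Let $B_1$ be the space of formal sums $u=\sum_{a\ne0}n_a[a]$, where $[a]=[-a]$, $n_a\in\Q$ and $\sum n_a=0$. The function $G_u=\sum n_aG(a/N,\tau)$ is a combination of logarithms of Siegel units.

Given distinct $p_1,\dots,p_4\in(\Z/N)/\pm1$, write $\wp_i=\wp(p_i/N,\tau)$. Following \cite{Br1}, we form the modular unit
\[
U=U(p_1,p_2,p_3,p_4)=\frac{(\wp_1-\wp_2)(\wp_3-\wp_4)}{(\wp_1-\wp_3)(\wp_2-\wp_4)}.
\]
It is not constant, since it degenerates at the cusp $0$. Exchanging $p_2$ and $p_4$ gives $1-U$. Put $e_{ij}=[p_i-p_j]+[p_i+p_j]$, and
\[
s_1=e_{12}+e_{34},\qquad s_2=e_{13}+e_{24},\qquad s_3=e_{14}+e_{23}.
\]
We set $[U]=s_1-s_2$, so that $[1-U]=s_3-s_2$. The factorization of $\wp_i-\wp_j$ into theta functions gives $G_{[U]}=\log|U|^2$.

\begin{definition}
Attach symbols $\{U\}_2$ and $\{U\}_3$ to each quadruple. Let $B_2$ be spanned by the $\{U\}_2$, modulo antisymmetry in the $p_i$ and the five-term relations. Let $B_3$ be freely spanned by the $\{U\}_3$. Let $\B$ be the exterior algebra on $B_1\oplus B_2\oplus B_3$, where $B_j$ has degree $1$ and weight $j$, with differential
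\[
dB_1=0,\qquad d\{U\}_2=[1-U]\,[U],\qquad d\{U\}_3=[U]\,\{U\}_2.
\]
A \emph{polylogarithmic cocycle} of level $N$ is a closed element of $\B$ of degree $2$.
\end{definition}

Thus cocycles of weight $3$ lie in $B_2\otimes B_1$, and cocycles of weight $4$ lie in $(B_3\otimes B_1)\oplus\bigwedge^2B_2$, as in Goncharov's complexes \cite{Go1}.

To define regulators we use a commutative model of the Deligne complex. For a complex manifold $Z$, let $\A(Z,m)$ consist of the forms on $Z\times[0,1]$, polynomial in the last variable $t$, whose restrictions to $t=0$ and $t=1$ lie in the Hodge filtration $F^m$ and in $\bar F^m$ respectively. Since $Y$ is a curve, integration over $t$ gives
\begin{equation}\label{del}
H^j(\A(Y,m))\cong H^{j-1}(Y,\C)\qquad(m\ge2).
\end{equation}
For a function $h$, put
\[
\lambda(h)=\frac{(1-t)\,\partial h-t\,\bar\partial h-h\,dt}{2\pi i},\qquad\text{so that}\qquad d\lambda(h)=\frac{\bar\partial\partial h}{2\pi i}.
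\]

\begin{definition}
A \emph{realization} is a weight preserving map of differential graded algebras $\kappa:\B\to\bigoplus_m\A(Y,m)$ with $\kappa(u)=\lambda(G_u)$ for $u\in B_1$. The regulator of a cocycle of weight $n$ is
\[
\reg\xi=(2\pi i)^n\int_{t=0}^1\kappa(\xi)\ \in H^1(Y,\C).
\]
An \emph{$E$-cycle} is a class $\gamma\in H_1(Y,\Q)$, fixed by the diamond operators, such that $\int_\gamma T_p\alpha=a_p\int_\gamma\alpha$ for all $\alpha\in H^1(Y,\C)$ and $p\nmid N$. Here $a_p=a_p(E)$.
\end{definition}

We construct a realization in Proposition \ref{lift}. The choice does not matter.

\begin{lemma}\label{indep}
If $\gamma$ is an $E$-cycle, then $\int_\gamma\reg\xi$ is independent of $\kappa$.
\end{lemma}
\begin{proof}
Since $\B$ is free, we may change the image of a generator by an exact form, adjusting those of higher weight, without changing the homotopy class of $\kappa$. By \eqref{del} we may therefore assume that two realizations differ on $\{U\}_2$ by $c\,dt$, with $c$ constant. The equation for $\{U\}_3$ shows that $c\,\lambda(G_{[U]})\,dt$ is exact. Its class is $\pm c\,d\arg U/2\pi$, so $c=0$. Likewise we may assume that they differ on $B_3$ by constant multiples of $dt$. The regulators then differ by a combination of arguments of modular units. These are Eisenstein classes, which vanish on $\gamma$.
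\end{proof}

\section{A complex of lines and its currents}\label{s3}

Group homology has rational coefficients unless others are shown. Put $V=\Q^m$ and $R=\Z[1/2]$.

\begin{definition}
A \emph{symbol} $[\ell_1,\dots,\ell_e;L;M,\Lambda,x]$, of weight $m$ and degree $2m-e$, consists of
\begin{itemize}
\item lines $\ell_1,\dots,\ell_e$ and a subspace $L$ of $V$, whose sum we call $S$;
\item an $R$-lattice $M$ in $V$, and a $\Z$-lattice $\Lambda$ in $S$ with $R\Lambda=M\cap S$;
\item an element $x$ of $(\Lambda/\Lambda\cap L)\otimes\Z/N$.
\end{itemize}
Symbols are alternating in the lines, and vanish if some $\ell_i\subset L$. Let $C_m$ be the $\Q$-span of the symbols with $(L,x)\ne(0,0)$.
\end{definition}

The differential is $d=\sum_i(-1)^{i-1}(d_i'-d_i'')$. The \emph{deletion} $d_i'$ omits $\ell_i$ and intersects $\Lambda$ with the new $S$. It gives zero unless $x$ comes from this smaller lattice. The \emph{absorption} $d_i''$ omits $\ell_i$, replaces $L$ by $L+\ell_i$, and projects $x$. These operations commute for different lines, so $d^2=0$. Direct sum gives a product $C_m\otimes C_{m'}\to C_{m+m'}$.

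For a complex $C$ of $\GL_m(\Q)$-modules, let $C^\natural$ be the total bar complex computing $H_*(\GL_m(\Q),C)$, divided by the conjugation action of the permutation matrices. The division does not change the homology, and it makes the shuffle product graded commutative. Bar degree $j$ counts as cohomological degree $-j$. The functor $\natural$ is exact and preserves quasi-isomorphisms. We obtain a commutative differential graded algebra
\[
K=\Q\oplus\bigoplus_{m\ge1}K_m,\qquad K_m=C_m^\natural.
\]
Using $\Z$ in place of $R$ gives a second algebra $K^{\Z}$, which maps to $K$.

For $p\nmid2N$, let $\T_p$ send a symbol to the sum of the symbols obtained from all $M'\supset M$ of index $p$. Here $\Lambda$ is replaced by $\Lambda'=\Lambda[1/p]\cap M'$, and $x$ by its image. The $\T_p$ commute with one another, with $d$, and with $\GL_m(\Q)$.

We now attach a current to each symbol. Write $z=x_1\tau+x_2$ with $x_1,x_2$ real, and let $\mu=dx_2\wedge dx_1$. This is a closed $(1,1)$-form on $\E$. The current $\g=\lambda(G)$ is even, and
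\begin{equation}\label{dg}
d\g=\delta_0-\mu.
\end{equation}
Translations by constant $(x_1,x_2)$ are holomorphic, and $G$ has mean zero. Hence the average of $\g$ over these translations vanishes. By \eqref{green}, the direct image of $\g$ under an isogeny is again $\g$, and the same is true of $\mu$.

Given a symbol, let $\g_\ell$ be the direct image of $\g$ under $\E\cong(\Lambda\cap\ell)\otimes\E\subset\Lambda\otimes\E$. Let $\mu_L$ be the direct image of $\mu\times\dots\times\mu$ from $(\Lambda\cap L)\otimes\E$. Form the fibrewise convolution
\begin{equation}\label{conv}
\g_{\ell_1}*\dots*\g_{\ell_e}*\mu_L
\end{equation}
on $\Lambda\otimes\E$. This is defined because all factors depend smoothly on $\tau$, as currents in the real coordinates. Convolution with $\mu_L$ is averaging over the subtorus belonging to $L$. Therefore
\begin{equation}\label{avg}
\mu_\ell*\mu_L=\mu_{L+\ell},\qquad\text{and}\qquad\g_\ell*\mu_L=0\ \text{ if }\ell\subset L.
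\end{equation}
Lift $x$ to a torsion section, take the germ of \eqref{conv} along it, and translate the germ to the origin. The result does not depend on the lift. If $\mathcal L$ is the Lie algebra bundle of $\E$, it is a germ along the zero section of $S\otimes\mathcal L$. We push it into $V\otimes\mathcal L$, and call the resulting map on symbols $\rho$.

Let $\A_m$ be the complex of germs of $\A(V\otimes\mathcal L,m)$ along the zero section. Let $\D_m$ be the corresponding complex of currents depending smoothly on $\tau$. Then $\rho$ maps $C_m$ to $\D_m$. The inclusion $\A_m\subset\D_m$ is a quasi-isomorphism, because the Dolbeault lemma and its conjugate hold in both. (The usual proof with the Cauchy kernel preserves smoothness in $\tau$.) Projecting to bar degree zero and restricting to the zero section gives the last of the maps
\begin{equation}\label{zig}
K_m\xrightarrow{\ \rho\ }\D_m^\natural\xleftarrow{\ \sim\ }\A_m^\natural\longrightarrow\A(Y,m).
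\end{equation}

\begin{proposition}\label{hecke}
The maps \eqref{zig} respect differentials and products. For $m\ge2$, the induced map $\mathbf r:H^2(K_m)\to H^1(Y,\C)$ satisfies
\begin{equation}\label{theta}
\mathbf r\circ\T_p=(T_p+p^2+\dots+p^{m-1})\circ\mathbf r.
\end{equation}
\end{proposition}
\begin{proof}
By construction $\rho$ is equivariant and multiplicative. It commutes with $d$ by \eqref{dg} and \eqref{avg}.

For $v\in\Lambda\otimes\E[p]$, let $\rho_v$ be the germ of \eqref{conv} at $x+v$. We view $v$ as a matrix over $\mathbb F_p$ with two columns. The current for $\Lambda'$ is the direct image of the current for $\Lambda$, so its germ is the sum of the $\rho_v$ over the kernel of $\Lambda\otimes\E\to\Lambda'\otimes\E$. A matrix of rank one lies in exactly one such kernel, and a matrix of rank two lies in none. Hence
\[
\rho\circ\T_p=\sum_{\operatorname{rank}v=1}\rho_v+(1+p+\dots+p^{m-1})\rho_0.
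\]
The operator $T_p$ is the sum over the $p+1$ quotients of $\E$ by subgroups of order $p$. It acts on all of $\D_m$ and $\A_m$, since isogenies identify Lie algebras. The same count gives
\[
T_p\circ\rho=\sum_{\operatorname{rank}v=1}\rho_v+(1+p)\rho_0,
\]
and \eqref{theta} follows.
\end{proof}

\section{The parabolic filtration}\label{s4}

The \emph{type} of a symbol is $(m_1,m_2,m_3)=(\dim L,\dim Q,\dim V/S)$, where $Q=S/L$. Note that $S\ne0$. The differential does not decrease $m_1$ or $m_3$, so $K_m$ has a filtration with one piece $K[m_1,m_2,m_3]$ for each type. Let $K_m\langle c\rangle$ be the subquotient on which $m_3=c$. We write $\St$ for the Steinberg module of $Q$, and $\Q[x]$ for the vector space with the allowed values of $x$ as a basis.

\begin{proposition}\label{filt}
\begin{enumerate}
\item[(a)] In both $K$ and $K^\Z$, the group $H^q$ of a piece is
\[
H_{2m-m_2-q}(P,\St\otimes\Q[x]),
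\]
where $P$ is the stabilizer of $(L,S,M,\Lambda)$. It is finite-dimensional.
\item[(b)] Projection to $\GL(S)\times\GL(V/S)$ induces an isomorphism
\[
H^q(K_m\langle c\rangle)\cong\bigoplus_l H_l(\GL_c(R))\otimes H^{q-2c+l}(K_{m-c}\langle0\rangle).
\]
\item[(c)] The group $H^q(K[m_1,m_2,m_3])$ is filtered by subquotients of
\begin{equation}\label{levi}
H_k(\GL_{m_1}(\Z),\mathbb S_\nu L)\otimes H_i(\GL_{m_2}(\Z),\St\otimes\Q[x]\otimes\mathbb S_{\nu'}Q^*)\otimes H_l(\GL_{m_3}(R)).
\end{equation}
Here $\nu$ is a partition of even size inside an $m_1\times m_2$ box, $\nu'$ is its transpose, $\mathbb S$ denotes a Schur functor, and
\begin{equation}\label{deg}
i+|\nu|+k+l=2m-m_2-q.
\end{equation}
On \eqref{levi} we have $\T_p=T^{(1)}+p^{m_1}T^{(2)}+p^{m_1+m_2}T^{(3)}$, where $T^{(j)}$ is the sum over superlattices of index $p$ in the $j$th factor.
\item[(d)] For $c=1,2$, the determinant induces $H_*(\GL_c(R))\cong H_*(R^\times)$, which lies in degrees $0$ and $1$. On it $T^{(3)}$ acts by $1+\dots+p^{c-1}$.
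\end{enumerate}
\end{proposition}
\begin{proof}
(a) Fix $L$ and $S$ with $Q\neq0$. The lists of lines form the chain complex of a full simplex, modulo the subcomplex of lists that fail to span $Q$. That subcomplex is covered by one simplex for each proper nonzero subspace of $Q$, so it has the homotopy type of the Tits building. By the Solomon--Tits theorem the homology is $\St$, placed at $e=m_2$. If $Q=0$ there is only the empty list. Now apply Shapiro's lemma. Finite dimensionality follows from \cite{BS}.

(b) For fixed $S$ and $M$, the group $\Hom(M/M\cap S,M\cap S)$ acts trivially on symbols. The central element $2\in\GL_c(R)$ acts on its $j$th homology by $2^{-j}$. Hence only $j=0$ contributes.

(c) Replace the lattices by the three lattices that they induce in $L$, $Q$ and $V/S$. The rational points of the unipotent radical act transitively on the fibres of this map, and the stabilizers have the same rational homology as the whole radical. So the homology is unchanged. Counting lines in $M/pM$ gives the formula for $\T_p$. Now argue as in (b), and use the Hochschild--Serre spectral sequence with
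\[
\textstyle\bigwedge^j(L\otimes Q^*)=\bigoplus_{|\nu|=j}\mathbb S_\nu L\otimes\mathbb S_{\nu'}Q^*.
\]
The element $-1\in\GL_{m_1}(\Z)$ kills the terms with $|\nu|$ odd.

(d) The group $\SL_2(R)$ is an amalgam of two copies of $\SL_2(\Z)$ along $\Gamma_0(2)$ \cite{Se}. Its reduced homology is therefore $H_2\cong H_1(\Gamma_0(2))=\Q$, on which $\operatorname{diag}(-1,1)$ acts by $-1$. This gives the first assertion. The homology thus injects into $H_*(\GL_c(\Q))$, so a Hecke operator acts by its degree.
\end{proof}

\section{Lifting dilogarithms and trilogarithms}\label{s5}

\begin{proposition}\label{lift}
There is a map of differential graded algebras $\iota:\B\to K$, and a realization for which $\reg\xi=(2\pi i)^n\mathbf r(\iota\xi)$ on all cocycles of weight $n$.
\end{proposition}
\begin{proof}
Let $J_m\subset C_m$ be spanned by the symbols with $m_3\ge1$ or $m_1\ge2$. These form a differential ideal. Let $\W_m$ be the space of $\GL_m(\Q)$-coinvariants of $C_m/J_m$. The remaining symbols have finite stabilizers, so the kernel of the surjection $K_m\to\W_m$ is quasi-isomorphic to $J_m^\natural$. The same holds for $K^\Z$, with the same $\W$. We first map $\B$ to $\W$, and then lift.

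\emph{The map to $\W$.} For $a\in\Z/N$, let $\langle a\rangle$ be the symbol of weight one with one line, $L=0$ and $x=a$. Send $[a]$ to $\langle a\rangle$. Sums with $\sum n_a=0$ are closed, already in $K_1^\Z$. Define two more symbols with $L=0$, in each of which the $e_i$ span the lattice and the lines:
\begin{align*}
\tri(a,b,c):&\quad e_1+e_2+e_3=0,&x&=ae_1+be_2+ce_3,\\
\tree(a,b\,|\,c,d):&\quad e_1+e_2+e_3=0,\ \ e_3=e_4+e_5,&x&=ae_1+be_2+ce_4+de_5.
\end{align*}
The first is alternating. The second is alternating in $a,b$ and in $c,d$. In particular both vanish when $x=0$, so we may compute in the larger complex where $(L,x)=(0,0)$ is allowed. Apart from absorptions,
\begin{align}
d\tri&=\langle a-b\rangle\langle a-c\rangle+\langle a-c\rangle\langle b-c\rangle+\langle b-c\rangle\langle a-b\rangle,\label{dt}\\
d\tree&=\langle a-b\rangle\big(\tri(a,c,d)-\tri(b,c,d)\big)+\langle c-d\rangle\big(\tri(c,a,b)-\tri(d,a,b)\big)+d_3'\tree,\label{dh}
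\end{align}
and $d_3'\tree$ is alternating in all of $a,b,c,d$.

Extend $\tri$ and $\tree$ multilinearly to divisors on $\Z/N$. On even divisors of degree zero all absorptions vanish. Indeed, absorbing a line that carries one of the arguments gives a symbol independent of that argument. The only other case is $d_3''\tree$. It depends on $a,b$ only through $a-b$, and it is an odd function of $a-b$, so even divisors kill it.

Given a quadruple, let $P_i=(p_i)+(-p_i)$ and $\tri_{ijk}=\tri(P_i,P_j,P_k)$. Put $A=P_1-P_4$ and $B=P_2-P_3$, and send
\begin{align*}
\{U\}_2&\longmapsto\tfrac12(\tri_{123}-\tri_{124}+\tri_{134}-\tri_{234})=-\tfrac12\tri(P_1-P_2,A,B),\\
\{U\}_3&\longmapsto-\tfrac14\tree(A,B\,|\,A,B).
\end{align*}
The first formula respects antisymmetry and the five-term relations. By \eqref{dt} its differential is $s_1s_2+s_2s_3+s_3s_1=[1-U][U]$. Next, $\tri(a,A,B)$ is even in $a$, and $\tri(A,A,B)=\tri(B,A,B)=0$. So it is constant on the support of $A$, and also on the support of $B$. Since $\sum A_aB_b\langle a-b\rangle=2[U]$, equation \eqref{dh} gives
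\[
d\tree(A,B\,|\,A,B)=2[U]\,\tri(P_1-P_2,A,B).
\]
We have therefore defined a map of differential graded algebras $\B\to\W$.

\emph{Weight two.} The obstruction to lifting a generator of $B_2$ to $K^\Z$ lies in $H^2(J_2^{\Z,\natural})$. This group vanishes by Proposition \ref{filt}(a). The types with $m_2=0$ give $H_2$ of subgroups of the virtually free group $\GL_2(\Z)$. The type $(0,1,1)$ gives $H_1$ of the upper triangular group, which is killed by $-1$ acting on $V/S$.

\emph{Weight three.} The obstruction for a generator of $B_3$ now lies in $H^2(J_3^{\Z,\natural})$. We claim that it dies in $H^2(J_3^\natural)$; this is why we inverted $2$. The types $(2,1,0)$ and $(3,0,0)$ contribute nothing, because $H_1(\GL_2(\Z),\det)$ and $H_4(\GL_3(\Z))$ vanish. So the obstruction comes from the subcomplex with $m_3\ge1$.

By Proposition \ref{filt}(a), the complexes $K_1\langle0\rangle$ and $K_2\langle0\rangle$ have no cohomology in degrees $\le0$. Parts (b) and (d) then give $H^2(K_3\langle2\rangle)=0$. It is thus enough to examine the image of the obstruction in
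\[
H^2(K_3\langle1\rangle)=H_1(R^\times)\otimes H^1(K_2\langle0\rangle).
\]
The map to this group factors through $H_1(\Z^\times)\otimes H^1(K_2\langle0\rangle)=0$. This proves the claim and constructs $\iota$.

Finally, $\rho\iota$ sends $B_1$ to smooth germs, and the germ of $u$ restricts to $\lambda(G_u)$. The algebra $\B$ is obtained from $\bigwedge B_1$ by freely adjoining generators in order of weight. By the lifting lemma for such algebras, $\rho\iota$ lifts up to homotopy through the quasi-isomorphism in \eqref{zig}, with no change on $B_1$. Restricting to the zero section gives the realization.
\end{proof}

\section{Hecke eigenvalues}\label{s6}

From now on $n\in\{3,4\}$. For a finite-dimensional Hecke module $H$, let $H_E$ be the generalized eigenspace for the system
\begin{equation}\label{system}
\T_p\longmapsto a_p+p^2+\dots+p^{n-1}\qquad(p\nmid2N).
\end{equation}
The functor $H\mapsto H_E$ is exact. If $\gamma$ is an $E$-cycle, then by \eqref{theta} the functional $z\mapsto\int_\gamma\mathbf r(z)$ factors through the projection to $H^2(K_n)_E$.

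We recall the facts that we need about congruence subgroups $\Gamma$ of $\GL_b(\Z)$. Let $\mathbb V$ be irreducible of highest weight $(\nu_1,\dots,\nu_b)$, and call the integers $\nu_j+b-j$ its \emph{exponents}.

\begin{enumerate}
\item[(A)] Borel--Serre duality \cite{BS} identifies $H_i(\Gamma,\St\otimes\mathbb V)$ with $H^q(\Gamma,\mathbb V)$ for $q=\binom b2-i$, up to an orientation character and compatibly with Hecke correspondences.
\item[(B)] By Franke \cite{Fr}, every system of eigenvalues in the homology or cohomology is automorphic. The infinitesimal characters of its cuspidal support $\pi_1,\dots,\pi_s$ divide the exponents into \emph{blocks}. The superlattice operator has eigenvalue $\sum p^{w_j}\alpha_p(\pi_j)$, where $w_j$ is the mean of the $j$th block and $\alpha_p$ is the trace of the unitary Satake parameter. For a block of size one, $\alpha_p$ is a Dirichlet character. In all cases $\alpha_p=o(p^{1/2})$ \cite{LRS}. At level one the $\pi_j$ are everywhere unramified.
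\item[(C)] By Franke's spectral sequence \cite[\S7.4]{Fr}, a system occurring in $H^q$ is induced from a discrete automorphic representation of a standard Levi subgroup that has cohomology in degree $q-\ell(w)$. Here $w$ is a Kostant representative such that $-w(\nu+\rho)$, restricted to the split centre of the Levi subgroup, lies in the closed positive chamber. In other words, $w$ shuffles the decreasing list of exponents into the Levi factors so that their means weakly increase.
\end{enumerate}

\begin{proposition}\label{vanish}
In weight $n$, the group $H^2(K[m_1,m_2,m_3])_E$ vanishes unless the type is $(n-2,2,0)$. For that type, only the term of \eqref{levi} with $i=k=l=0$ contributes.
\end{proposition}
\begin{proof}
Suppose that \eqref{system} occurs in \eqref{levi} with $q=2$. First let $m_3=3$, so that $\dim S=1$. For $p\equiv1\pmod N$ we have $\T_p=1+pT^{(3)}$. The eigenvalues of $T^{(3)}$ are algebraic integers, so $a_p\equiv1\pmod p$. By Hasse's bound $a_p=1$ for all large such $p$. This is false, since $a_p$ is even when $p$ also splits completely in $\Q(E[2])$.

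Now let $m_3\le2$. The exponents of the first factor are $\nu_j+m_1-j$. Those of the second, shifted by $m_1$, are $m_1-1+j-\nu_j'$. Together they make up $\{0,\dots,m_1+m_2-1\}$ \cite[I.1.7]{Ma}. By (B) and Proposition \ref{filt}(d), the eigenvalue of $\T_p$ is therefore a sum over the blocks of a partition of $\{0,\dots,n-1\}$. The third factor supplies only blocks of size one.

A block of size at least two inside $\{0,\dots,j\}$ contributes $o(p^j)$. Comparison with \eqref{system} shows that $\{n-1\}$ is a block whose character tends to $1$ along the primes, and so is trivial. Subtracting its contribution, we find the same for $\{2\}$ when $n=4$. What remains is $a_p=O(p^{1/2})$, so $\{0,1\}$ is a single block. It belongs to a cusp form of weight two. There is no such form of level one, so this block lies in the second factor, and $m_2\ge2$.

Apply (C) to the second factor. Its other blocks have size one, so our cusp form occupies a Levi factor $\GL_2$ by itself, and contributes at least $1$ to the degree. Its two exponents are smaller than the other $m_2-2$, so $w$ moves them past all the others. Hence $\ell(w)\ge2(m_2-2)$, and (A) gives
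\begin{equation}\label{bound}
i\le\binom{m_2}2-(2m_2-3).
\end{equation}
Thus $i\le1$ if $m_2=4$, and $i=0$ if $m_2\le3$.

We compare this with \eqref{deg}, recalling that $|\nu|$ is even and that here $k,l\le1$. If $m_2=n$, then $i=n-2$, contrary to \eqref{bound}. If $n=4$ and $m_2=3$, then $k=0$ and $|\nu|+l=3$. This is impossible, because one of $|\nu|$ and $l$ is zero. If $m_2=2$, then $|\nu|+k+l=2m_1+2m_3$. Here $|\nu|\le2m_1$, and $k=0$ unless $m_1=2$. This forces $m_3=0$ and $|\nu|=2m_1$.
\end{proof}

\section{Reduction to a lattice sum, and the proof of Theorem \ref{thm2}}\label{s7}

In this section $k=n-2$. We construct cycles which account for the surviving term, and then compute their regulators.

Write $V=L\oplus\Q f_1\oplus\Q f_2$ with $L=\Q^k$, and take the standard lattices. Let $\phi_1,\phi_2:\Z/N\to\Q$ satisfy
\begin{equation}\label{phi}
\phi_j(0)=0,\qquad\sum_x\phi_j(x)=0.
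\end{equation}
Let $\Delta$ be the oriented chain complex of the full simplex with vertex set $\Z^k$. It is a free resolution of $\Q$ over $\Z^k$. For a simplex $\sigma$, let $\ell^j_\sigma$ be the list of the lines $\Q(v+f_j)$ with $v\in\sigma$. Consider the map
\begin{equation}\label{beta}
\sigma_1\otimes\sigma_2\longmapsto\pm\sum_{x_1,x_2}\phi_1(x_1)\phi_2(x_2)\,[\ell^1_{\sigma_1},\ell^2_{\sigma_2};L;R^n,\Z^n,x_1f_1+x_2f_2].
\end{equation}
By \eqref{phi}, all absorptions vanish, and so does the deletion of the only vertex of a simplex. With the usual signs, \eqref{beta} is thus a chain map $\Delta\otimes\Delta\to C_n$. It is equivariant for the unipotent group $\Hom(\Z^2,\Z^k)$.

The fundamental class of this group is represented in the coinvariants by $c\otimes c$, where
\[
c=(0,e_1)\quad(k=1),\qquad c=(0,e_1,e_2)+(0,-e_1,-e_2)\quad(k=2).
\]
Its image is a class $\beta(\phi_1,\phi_2)\in H^2(K_n)$.

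\begin{proposition}\label{span}
The projections of the classes $\beta(\phi_1,\phi_2)$ span $H^2(K_n)_E$.
\end{proposition}
\begin{proof}
These classes are defined in the subcomplex $K'$ where $m_1\ge k$. By Proposition \ref{vanish}, $H^2(K')_E$ surjects onto $H^2(K_n)_E$ and injects into $H^2(K[k,2,0])_E$. The last group is a quotient of $\M_E$, where
\[
\M=H_0\big(\GL_2(\Z),\St\otimes\Q[(\Z/N)^2]\otimes{\det}^{-k}\big).
\]
The space $\M$ is spanned by the Manin symbols
\[
(x_1,x_2)=\{\Q f_1,\Q f_2\}\otimes(x_1f_1+x_2f_2).
\]
They have parity $(-1)^k$ in each variable, and $\beta$ corresponds to $\pm\sum\phi_1(x_1)\phi_2(x_2)\,(x_1,x_2)$. We show that these sums span a space containing $\M_E$. For $k=1$ they span $\M$, since every odd function satisfies \eqref{phi}.

For $k=2$, let $\psi$ be a functional that vanishes on them. It is even and antisymmetric. Hence there are even functions $A,A'$ with
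\[
\psi(x_1,x_2)=A(x_1)-A(x_2),\qquad\psi(x_1,0)=A(x_1)-A'(x_1)\qquad(x_1,x_2\ne0).
\]
Define $F(\ell,x)$ to be $A(x\bmod\ell)$ if $x\bmod\ell\neq0$, and $A'(x)$ otherwise. This function is $\GL_2(\Z)$-invariant, and $\psi(\{\ell_1,\ell_2\}\otimes x)=F(\ell_2,x)-F(\ell_1,x)$. So $\psi$ factors through the boundary map to the cusps. The Hecke eigenvalues there are Eisenstein, so $\psi$ vanishes on $\M_E$.
\end{proof}

For a function $\psi$ on $(\Z/N)^2$ and an integer matrix $A$, let $\psi(A)$ denote the value of $\psi$ on the first column of $A$. On $\C\setminus\mathbb R$ put $\vartheta=\arg\zeta$ and $\Phi=\pi^{-1}\sin^{2n-2}\vartheta\,d\vartheta$. Define
\begin{equation}\label{lattice}
\Theta_\psi=\sum_{\substack{A\in M_2(\Z)\\ \det A\ne0}}\frac{\psi(A)}{(\det A)^n}\,A^*\Phi.
\end{equation}
The next proof shows that this sum converges absolutely and locally uniformly. It is a closed $1$-form on $Y$.

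\begin{proposition}\label{sum}
The class $(2\pi i)^{2n-1}\mathbf r(\beta(\phi_1,\phi_2))$ is a rational multiple of $\Theta_\psi$, where
\[
\psi(c_1,c_2)=\sum_{x_1,x_2}\phi_1(x_1)\phi_2(x_2)e^{-2\pi i(c_1x_1+c_2x_2)/N}.
\]
\end{proposition}
\begin{proof}
Let $\theta=dz-(\Im z/y)\,d\tau$, which vanishes on torsion sections. Differentiating \eqref{green} gives $\g=\sum_{\omega\ne0}\chi_\omega\cdot(h_\omega+l_\omega)$, with
\[
h_\omega=-\frac1\pi\lambda\left(\frac y{|\omega|^2}\right),\qquad
l_\omega=-\frac1{2\pi i}\left((1-t)\frac\theta\omega+t\frac{\bar\theta}{\bar\omega}\right).
\]
The currents attached to \eqref{beta} are invariant along $L$. Their coefficients are combinations of products of two series $\sum\chi_\omega(z_j)\omega^{-a}\bar\omega^{-b}$, one for each $f_j$. Such a series is smooth where $z_j\ne0$. Since $\phi_j(0)=0$, all the germs are smooth. So $\mathbf r(\beta)$ is obtained by restricting the current of $c\otimes c$ to the torsion sections.

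On $\E^k\times\E$, the simplex $(0,e_1,\dots,e_k)$ gives the average over $w$ of
\[
\g(z-w_1-\dots-w_k)\,\g(w_1)\cdots\g(w_k).
\]
Averaging forces all the frequencies to be equal. On $z=x$ the result is
\[
e_x(w)=(k+1)\sum_{\omega\neq0}\chi_\omega(x)\,h_\omega\,l_\omega(w_1)\cdots l_\omega(w_k),
\]
which converges absolutely. For $k=2$ the second triangle gives the same form. The convolution of two such currents, restricted to the origin of $\E^k$, is $\int_{\E^k}e_{x_1}(w)e_{x_2}(-w)$. Up to a rational factor, therefore,
\begin{equation}\label{rbeta}
\mathbf r(\beta)=\sum_{\omega_1,\omega_2\neq0}\psi(A)\int_{t=0}^1h_{\omega_1}h_{\omega_2}\left(\int_\E l_{\omega_1}l_{\omega_2}\right)^k,
\end{equation}
where $\omega_j=c_j\tau+d_j$ and $A$ has rows $(c_j,d_j)$.

Put $D=\det A$ and $\zeta=\omega_1/\omega_2=A\tau$. Then $\sin\vartheta=Dy/|\omega_1\omega_2|$, and
\[
\int_\E l_{\omega_1}l_{\omega_2}=\frac{t(1-t)Dy^2}{\pi^2|\omega_1\omega_2|^2}.
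\]
This vanishes if $D=0$, and otherwise equals $t(1-t)\sin^2\vartheta/(\pi^2D)$. The coefficient of $dt$ in $h_{\omega_1}h_{\omega_2}$ is
\[
\pm\frac{\sin^2\vartheta}{4\pi^4D^2}\left((1-t)\frac{d\zeta}\zeta-t\frac{d\bar\zeta}{\bar\zeta}\right).
\]
Integrating the bracket against $t^k(1-t)^k$ gives a rational multiple of $i\,d\vartheta$. Each term of \eqref{rbeta} is thus a fixed rational multiple of $i\pi^{1-2n}\psi(A)D^{-n}A^*\Phi$.
\end{proof}

\begin{proposition}\label{eval}
If $\gamma$ is an $E$-cycle and $\psi$ is as above, then $\int_\gamma\Theta_\psi\in\Q\,L(E,n)$.
\end{proposition}
\begin{proof}
Since $\gamma$ is fixed by the diamond operators, we may average $\psi$ over $(\Z/N)^\times$. By Galois theory the average takes rational values.

We may also assume that $\psi$ is supported on columns with $\gcd(c_1,c_2,N)=j$, for a single $j$. Dividing the first column by $j$ shows that $\Theta_\psi$ is the pullback, under $\tau\mapsto j\tau$, of a sum of the same kind at level $N'=N/j$, supported on columns primitive modulo $N'$. This map commutes with the Hecke and diamond operators prime to $N$. We replace $\gamma$ by its image and work at level $N'$.

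Every $A$ in the sum now factors as $A_0A_1$, where $A_0\in\GL_2(\Z)$, $\det A_1>0$, and the first column of $A_1$ is $(1,0)$ modulo $N'$. The factorization is unique up to $\Gamma_1(N')$. Hence
\[
\Theta_\psi=\sum_{D=1}^\infty\frac{T_D\,\Theta^0}{D^n},\qquad\Theta^0=\sum_{A\in\GL_2(\Z)}\psi(A)(\det A)^nA^*\Phi.
\]

The periods of $\Theta^0$ are rational. Indeed, on each half-plane $\Phi$ has a primitive that takes rational constant values on the two real half-lines. For hyperbolic $g\in\Gamma_1(N')$, the integral of $\Theta^0$ from $\tau$ to $g\tau$ telescopes along each coset $A\langle g\rangle$. Each coset contributes a number from a fixed finite set of rationals. As the series converges, only finitely many contributions are nonzero. Hyperbolic elements generate the homology, so the assertion follows.

Finally, $\sum T_DD^{-n}$ has an Euler product, which converges on $H^1$ because $n\ge3$. The factors at $p\nmid N$ act on $\gamma$ by the corresponding factors of $L(E,n)$. The remaining factors are finitely many rational operators.
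\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{indep} and Proposition \ref{lift}, $\int_\gamma\reg\xi=(2\pi i)^n\int_\gamma\mathbf r(\iota\xi)$. This depends only on the projection of $\iota\xi$ to $H^2(K_n)_E$. By Proposition \ref{span} we may replace $\iota\xi$ by a rational combination of the classes $\beta$. Propositions \ref{sum} and \ref{eval} complete the proof.
\end{proof}

\section{Proof of the formula for $F_4(3,5)$}\label{s8}

Let $N=15$, $U=U(2,7,3,1)$ and $V=U(4,1,6,2)$. Brunault \cite[\S2]{Br2} proved that these functions (his $-x$ and $-y$) identify $X_1(15)$ with the closure in $\mathbb P^1\times\mathbb P^1$ of the curve
\begin{equation}\label{curve}
(1-U)^2(1-V)^2=UV.
\end{equation}
From the definitions,
\begin{align*}
[U]&=[2]+[4]-[1]-[7],&[1-U]&=[3]+[4]-[6]-[7],\\
[V]&=[4]+[7]-[1]-[2],&[1-V]&=[6]+[7]-[1]-[3].
\end{align*}
Put $W=(1-U)^2/U$ and $w=2[1-U]-[U]$. Then $2[1-V]-[V]=-w$.

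The diamond operators are generated by doubling the indices. This sends $U$ to $V$, and $V$ to $U(7,2,3,4)$. The last unit has class $-[U]$, and like $U$ it is positive on the imaginary axis. So the generator acts by
\[
\delta(U,V)=(V,1/U).
\]

Define
\[
u_1=[U],\qquad u_2=2\{U\}_2,\qquad u_3=-2\{U\}_3-4\{1-U\}_3,
\]
and define $v_1,v_2,v_3$ in the same way from $V$. Then $du_{j+1}=wu_j$ and $dv_{j+1}=-wv_j$. It follows that
\[
\xi=u_1v_3+u_2v_2+u_3v_1
\]
is a cocycle of weight $4$.

For $|X|,|X'|<2$, substitute $U=e^{2i\arcsin(X/2)}$ and $V=e^{2i\arcsin(X'/2)}$. Then $W=-X^2$, and \eqref{curve} becomes $XX'=\pm1$. Let $\sigma_\pm(\varrho)$ be the loop $|X|=\varrho$, $X'=\pm1/X$, oriented counterclockwise in $X$. We use radii close to $1$ for which these loops miss the cusps.

\begin{proposition}\label{period}
Let $H$ be the series in \eqref{main}. Up to one overall sign,
\[
\int_{\sigma_\pm(\varrho)}\reg\xi=\pm16\pi i\,H.
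\]
Moreover, $\reg\xi$ has no residue at the cusps where $W\ne0,\infty$.
\end{proposition}
\begin{proof}
We work with a real formal variable $s$, modulo $s^3$. Put
\[
\mathbf u=\sum_{j=1}^3(2\pi i)^j\kappa(u_j)s^{j-1},\qquad
\mathbf v=\sum_{j=1}^3(2\pi i)^j\kappa(v_j)s^{j-1},\qquad\mathbf w=2\pi i\,\kappa(w).
\]
Then $d\mathbf u=s\mathbf w\mathbf u$ and $d\mathbf v=-s\mathbf w\mathbf v$. The period over a loop $\sigma$ is the coefficient of $s^2$ in the integral of $\mathbf u\mathbf v$ over the cylinder $\sigma\times[0,1]$. At $t=0$ the forms $\mathbf u,\mathbf v,\mathbf w$ restrict to $d\log U$, $d\log V$, $d\log W$. At $t=1$ they restrict to the negatives of the conjugates.

Consider the integrable equation
\begin{equation}\label{ode}
dF-s\mathbf wF=\mathbf u.
\end{equation}
Since $d\log U=i\sum\binom{2n}n16^{-n}X^{2n}dX$, it has at $t=0$ the single-valued solution
\[
F_0(s)=i\sum_{n=0}^\infty\binom{2n}n\frac{16^{-n}X^{2n+1}}{2n+1-2s}.
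\]
This extends uniquely to a solution $F$ on the cylinder, and $\mathbf u\mathbf v=d(F\mathbf v)$. At $t=1$ we must have
\[
F=-\overline{F_0(-s)}+c(s)\,\overline W^{-s}
\]
for some $c(s)\in\C[s]/(s^3)$. Because $W$ winds around the origin and $F$ is single-valued, $c(s)$ is a multiple of $s^2$. Because $V$ does not wind, this term contributes nothing to $\int F\mathbf v$.

By Stokes' theorem, the integral of $\mathbf u\mathbf v$ is $I(s)-\overline{I(-s)}$ up to orientation, where $I(s)=\int_\sigma F_0(s)\,d\log V$. On $\sigma_\pm$ we have
\[
d\log V=\mp i\sum_{n=0}^\infty\binom{2n}n16^{-n}X^{-2n-2}\,dX,
\]
and taking the residue gives
\[
I(s)=\pm2\pi i\sum_{n=0}^\infty\binom{2n}n^2\frac{256^{-n}}{2n+1-2s}.
\]
The coefficient of $s^2$ in $I(s)-\overline{I(-s)}$ is $\pm16\pi iH$.

Near a cusp where $W\ne0,\infty$, the functions $U,V,W$ are holomorphic and nonzero. For a small loop around it, take a solution of \eqref{ode} that is holomorphic on the disc at $t=0$. At $t=1$ every solution is antiholomorphic on the disc. Both boundary integrals vanish by Cauchy's theorem.
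\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We have $\delta(X,X')=(X',-X)$, so the cycle
\[
\sigma=\sigma_+(\varrho)-\sigma_-(1/\varrho)
\]
is fixed by $\delta$. By Proposition \ref{period}, its period is $\pm32\pi iH$.

Since $X_1(15)$ has genus one, the Hecke decomposition of $H_1(Y,\Q)$ gives $\sigma=\gamma+\epsilon$. Here $\gamma$ is an $E$-cycle, and $\epsilon$ is a $\delta$-invariant combination of small loops around cusps. The zeros and poles of $W$ are $(1,0)$, $(0,1)$, $(1,\infty)$ and $(\infty,1)$. They form one orbit under $\delta$, so we may assume that they have the same coefficient in $\epsilon$. All other residues of $\reg\xi$ vanish, so these four add up to zero. Hence $\int_\epsilon\reg\xi=0$.

Theorem \ref{thm2} now gives $32\pi iH\in\Q\,(2\pi i)^{-3}L(E,4)$. Both $H$ and $L(E,4)=F_4(3,5)$ are positive, which proves \eqref{main}.
\end{proof}

\section{Higher weights and conclusion}

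Two problems remain. The first is to prove that $r=32/3375$. Our argument expresses $r$ through the projection of $\iota\xi$ to $H^2(K_4)_E$, but we have not computed that projection.

The second is to pass beyond weight four. The top piece of $K_n$ requires $i=n-2$, and \eqref{bound} excludes this only for $n\le4$. From weight five onward, further Eisenstein classes may occur, and their regulators would have to be evaluated as well.

\end{document}
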